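# The dual cascade on a rapidly rotating β-plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that stationary solutions of the randomly forced two-dimensional Navier–Stokes equations on a β-plane have a direct enstrophy cascade and an inverse energy cascade. No hypothesis is made on the solutions. The fluid fills a wide free-slip channel, is stirred in a band along one wall, and has small viscosity and large β. Asymptotically, all the injected enstrophy goes to small scales, and all the injected energy goes to a large-scale zonal flow that is not itself forced. The five classical third-order laws hold, with explicit inertial ranges and error bounds.

## 1. Introduction

### 1.1 What was known

Kraichnan [15] and Batchelor [2] predicted that a stirred two-dimensional fluid sends its enstrophy to small scales and its energy to large scales. The exact form of this prediction is a set of laws for third-order structure functions, due to Eyink [13], Bernard [5], Lindborg [18] and Yakhot [23]. Their rigorous derivations for stationary solutions have been conditional.

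- Bedrossian, Coti Zelati, Punshon-Smith and Weber [4] derived the laws from an assumption called *weak anomalous dissipation*.
- Dudley [11] showed that the laws are equivalent to the escape of the dissipation to the wavenumbers $0$ and $\infty$.
- On the β-plane, Cacchiò, Hannani and Staffilani derived the direct cascade from an assumed uniform bound on the enstrophy [8]. They later derived both cascades from weak anomalous dissipation [9].

To my knowledge, none of these conditions had been verified for any additive forcing, with or without rotation. For fixed linear friction, the viscous dissipation of enstrophy is known to vanish with the viscosity [10, 6].

Unconditional flux laws are known for other problems, such as passive scalars [3] and specially constructed nonstationary three-dimensional flows [14]. Related rigorous results treat condensation in a stirred Galerkin model [20], averaging near an imposed Couette flow [1], and the limit $\beta\to\infty$ in a fixed box [16].

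### 1.2 Results

We study
$$
d\omega+(u\cdot\nabla\omega+\beta u_2)\,dt=(\nu\Delta-\alpha)\omega\,dt+\sigma\sum_{j=1}^J g_j\,dB_j,\qquad u=\nabla^\perp\Delta^{-1}\omega. \tag{1.1}
$$
Here $\nabla^\perp=(-\partial_y,\partial_x)$, the numbers $\nu,\beta,\sigma$ are positive, and the $B_j$ are independent Brownian motions. The domain is the channel $x\in\mathbb R/2\pi\mathbb Z$, $0<y<L$, with free-slip walls: $\omega=\Delta^{-1}\omega=0$ there. By reflection, we regard $\omega$ as a function on $\mathbb T=(\mathbb R/2\pi\mathbb Z)\times(\mathbb R/2L\mathbb Z)$ that is odd in $y$.

Write $\int f=\frac1{2\pi}\iint_{\mathbb T}f\,dx\,dy$, with corresponding norm $\|\cdot\|$ and inner product $\langle\cdot,\cdot\rangle$. The *zonal part* $\bar f$ is the average of $f$ in $x$, and the *eddy part* is $\tilde f=f-\bar f$. The zonal flow is $U=\bar u_1$.

The forcing profiles are fixed once and for all:
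$$
g_j=\Delta\varphi_j,\qquad \varphi_j=\sum_{0<|k|\le k_0}\varphi_{jk}(y)e^{ikx}\ \text{ real},\qquad \varphi_{jk}\in C_c^\infty(\mathbb R)\ \text{ odd}.
$$
They are not all zero, and are otherwise arbitrary. No zonal mode is forced. The injection rates of energy and enstrophy are $\sigma^2\varepsilon$ and $\sigma^2\eta$, where
$$
\varepsilon=\tfrac12\sum_j\|\nabla\varphi_j\|^2,\qquad \eta=\tfrac12\sum_j\|g_j\|^2 .
$$

Let $\delta f=f(\cdot+rn)-f$. Let $[\![F]\!]$ be the average of $\sigma^{-2}\mathbb E\int F$ over unit vectors $n$. The structure functions are
$$
S_\omega(r)=[\![\,|\delta\omega|^2\,\delta u\cdot n\,]\!],\qquad S_u(r)=[\![\,|\delta u|^2\,\delta u\cdot n\,]\!],\qquad S_\parallel(r)=[\![\,(\delta u\cdot n)^3\,]\!].
$$
Three parameters govern the problem:
$$
\lambda=\frac\beta\nu,\qquad R=\frac{\sigma}{\nu\sqrt\beta},\qquad D=\frac{\lambda}{R^2}.
$$
They are the viscous decay length of a Rossby wave, the Reynolds number at the forcing scale, and the width of the jet that forms.

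**Theorem 1 (dual cascade).** *Let $c=10^{-4}$. There are constants $R_0$ and $C$, depending only on the $\varphi_j$, with the following property. Suppose that*
$$
R_0\le R\le\lambda^{c},\qquad \lambda\le L\le\lambda^2,\qquad 0\le\alpha\le\nu\lambda^{-2}. \tag{1.2}
$$
*Then every stationary solution of (1.1) satisfies the following.*

*(i) Direct cascade. For $R^{-1/5}\le r\le1$,*
$$
\Big|\frac{S_\omega}{r}+2\eta\Big|+\Big|\frac{S_u}{r^3}-\frac\eta4\Big|+\Big|\frac{S_\parallel}{r^3}-\frac\eta8\Big|\le C\Big(r^2+(R^{1/5}r)^{-3/4}\Big).
$$

*(ii) Inverse cascade. For $1\le r\le D$,*
$$
\Big|\frac{S_u}{r}-2\varepsilon\Big|+\Big|\frac{S_\parallel}{r}-\frac{3\varepsilon}2\Big|\le C\Big(r^{-3/2}+(r/D)^{1/2}+R^{-2/5}\Big).
$$

*(iii) Jet formation.* $\ \nu\sigma^{-2}\,\mathbb E\|U\|^2\ge D^2/C\ $ *and* $\ \nu\sigma^{-2}\,\mathbb E\|\tilde u\|^2\le CR^{-2/5}$.

Theorem 1 follows from the next estimate, which supplies the information that earlier work had to assume. Here $\bar\omega_{\ge\mu}$ is the part of $\bar\omega$ with wavenumbers of modulus at least $\mu$.

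**Theorem 2.** *Under (1.2), every stationary solution satisfies, for $0<\mu\le1$,*
$$
\frac{\nu}{\sigma^2}\,\mathbb E\|\tilde\omega\|^2\le CR^{-2/5},\qquad \frac{\nu}{\sigma^2}\,\mathbb E\|\bar\omega_{\ge\mu}\|^2\le C\big((D\mu)^{-1/2}+D^{-2/5}\big).
$$

This is a nonlinear effect. Without the term $u\cdot\nabla\omega$, and with $\alpha=0$, the first quantity equals $\varepsilon$.

### 1.3 Scope

The theorems cover the following limits, with $L$ and $\alpha$ as in (1.2).

- **Fixed injection per unit area**, as in [4, 8, 9]. Take $L=\beta/\nu$ and $\sigma^2=2L$. Then $\sigma^{-2}\int$ is the spatial average and $R=\sqrt2\,\nu^{-3/2}$. The dual cascade holds as $\nu\to0$, for all $\beta$ exceeding a fixed power of $1/\nu$.
- **Fixed forcing.** Take $\sigma=1$, $\nu\to0$ and $\nu^{-2+c}\le\beta\ll\nu^{-2}$.
- **Fixed rotation.** Take $\beta=1$, $\nu\to0$ and $\nu\ll\sigma\le\nu^{1-c}$.

The threshold $R\sim1$ is the right one. If $L=\lambda$ and $R\to0$, then Lemma 3.2 with $\mu=\pi/L$ shows that the inverse energy flux vanishes. The exponent $c$ is not optimized.

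I do not treat $\beta=0$, fixed $\beta$ together with fixed $\sigma$, spatially homogeneous forcing, or the no-slip walls of [8, 9]. Nothing is claimed about power-law spectra. The proof does not pass through weak anomalous dissipation, which the energy balance rules out when $\alpha=0$.

### 1.4 The mechanism

The physical picture is classical [22]. Rossby waves leave the stirred band and drive an eastward jet there. The shear of the jet carries the waves to high wavenumbers and takes their energy. Formal quasilinear theories of this interaction appear in [12, 7].

The difficulty is to prove that *every* stationary state of the full equation behaves this way. There are four steps.

1. Conservation of potential vorticity makes the Fourier coefficients of $U$ almost nonnegative. So $U$ is almost maximal at the stirred wall (Lemma 3.3).
2. Such a flow cannot trap linear waves. So they keep little enstrophy near the wall (Lemma 4.1).
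3. The emitted waves have random phases. This forces the true eddy field to be close to a linear wave field (Proposition 5.1).
4. The momentum balance forbids much eddy enstrophy far from the wall (Lemma 3.4).

Together these show that the eddy enstrophy is small everywhere.

## 2. Preliminaries

Implied constants depend only on the $\varphi_j$, and $R_0$ is taken large. Stationary solutions exist and have finite moments in every Sobolev space [17, Chapter 2]. The standard proofs apply because $\partial_x\Delta^{-1}$ is bounded and skew-adjoint on each $H^s$, and oddness is preserved. This justifies all uses of Itô's formula below.

We use the orthonormal basis $e_\xi=(2L)^{-1/2}e^{i(kx+ly)}$, where $\xi=(k,l)\in\mathbb Z\times\frac\pi L\mathbb Z$. Eddy modes have $|\xi|\ge1$. A star denotes the complex conjugate or the adjoint. We fix a smooth even function $0\le\chi\le1$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$.

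### 2.1 Theorem 2 implies Theorem 1

This is the Kármán–Howarth–Monin argument of [4, 11], written in Fourier variables. Define the spectral measures of energy dissipation and injection by
$$
\mathcal E(\{\xi\})=\sigma^{-2}(\nu|\xi|^2+\alpha)\,\mathbb E|\hat u(\xi)|^2,\qquad \mathcal I(\{\xi\})=\tfrac12\sum_j|\xi|^2|\hat\varphi_j(\xi)|^2 .
$$
The β-term does not contribute to $d|\hat\omega(\xi)|^2$. Stationarity therefore gives
$$
-\mathbb E\operatorname{Re}\big[\widehat{u\cdot\nabla\omega}\;\hat\omega^*\big]=-|\xi|^2\,\mathbb E\operatorname{Re}\big[\widehat{u\cdot\nabla u}\cdot\hat u^*\big]=\sigma^2|\xi|^2(\mathcal E-\mathcal I)(\{\xi\}). \tag{2.1}
$$
Summing over $\xi$ shows that both measures have mass $\varepsilon$ and second moment $\eta$.

Let $\delta_hf=f(\cdot+h)-f$. For $f=\omega$ or $f=u$, integration by parts gives
$$
\nabla_h\cdot\int|\delta_hf|^2\delta_hu=-2\int(u\cdot\nabla f)\cdot\big(f(\cdot+h)+f(\cdot-h)\big).
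$$
Inserting (2.1) and integrating over $|h|\le r$ determines $S_\omega$ and $S_u$.

For $S_\parallel$, note that $T_{ijk}(h)=\int\delta_hu_i\,\delta_hu_j\,\delta_hu_k$ is a sum of terms $\pm\int u_iu_j\,u_k(\cdot\pm h)$ with permuted indices. By incompressibility, $\partial_i\partial_j\partial_kT_{ijk}=0$. Testing against radial functions gives $(r^3S_\parallel)'=3r^2S_u$. Altogether,
$$
S_\omega=2r\!\int\!|\xi|^2j_1\,d(\mathcal E-\mathcal I),\qquad S_u=2r\!\int\! j_1\,d(\mathcal E-\mathcal I),\qquad S_\parallel=\tfrac32r\!\int\! j_2\,d(\mathcal E-\mathcal I). \tag{2.2}
$$
The functions $j_i$ are evaluated at $s=r|\xi|$. In terms of Bessel functions,
$$
j_1(s)=\frac{2J_1(s)}s=1-\frac{s^2}8+O(s^4),\qquad j_2(s)=\frac{8J_2(s)}{s^2}=1-\frac{s^2}{12}+O(s^4),
$$
and $|j_i(s)|\lesssim\min(1,s^{-3/2})$.

Theorem 2 gives
$$
\mathcal E(|\xi|\ge\mu)\lesssim R^{-2/5}+(D\mu)^{-1/2}\qquad(0<\mu\le1). \tag{2.3}
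$$
Indeed, this is trivial if $\mu\le1/D$, and otherwise $\alpha\le\nu\mu^2$. Integrating in $\mu$, we get
$$
\int\min(1,r^2|\xi|^2)\,d\mathcal E\lesssim R^{-2/5}+(r/D)^{1/2}\qquad(r\ge1). \tag{2.4}
$$
Since $\mathcal I$ is supported in $|\xi|\ge1$, (2.2) and (2.4) prove (ii).

Now let $R^{-1/5}\le r\le1$. By (2.4), $\int\min(1,|\xi|^2)\,d\mathcal E\lesssim R^{-2/5}$. In the formulas for $S_u$ and $S_\parallel$ we may replace $j_i$ by $j_i-1$, because the two masses agree. In all three formulas, $\mathcal I$ then gives the main term of (i), with error $O(r^2)$.

The contribution of $\mathcal E$ to $S_u/r^3$ and $S_\parallel/r^3$ is $O(R^{-2/5}r^{-2})$. Splitting at $|\xi|=K\ge1$, its contribution to $S_\omega/r$ is $O(K^2R^{-2/5}+(Kr)^{-3/2})$. The choice $K^2=R^{1/5}/r$ proves (i).

Finally, take $\mu=C_1/D$ in (2.3), with $C_1$ large. Then
$$
\varepsilon/2\le\mathcal E(|\xi|<\mu)\le2\nu\mu^2\sigma^{-2}\,\mathbb E\|U\|^2 .
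$$
Together with $\|\tilde u\|\le\|\tilde\omega\|$, this proves (iii). ∎

### 2.2 Rescaling and moment bounds

From now on, measure time in units of $1/\nu$ and vorticity in units of $\sigma\beta^{-1/2}$. With $a=\alpha/\nu$ and $\mathcal L=-\partial_x\Delta^{-1}$, equation (1.1) becomes
$$
d\omega=\big[-R\,u\cdot\nabla\omega+\lambda\mathcal L\omega+(\Delta-a)\omega\big]dt+\sqrt\lambda\sum_jg_j\,dB_j. \tag{2.5}
$$
The prefactor $\nu/\sigma^2$ in Theorem 2 becomes $1/\lambda$.

Put $Z=\|\omega\|^2$ and $P=\|\nabla\omega\|^2+aZ$. Then
$$
dZ=2(\lambda\eta-P)\,dt+2\sqrt\lambda\sum_j\langle\omega,g_j\rangle\,dB_j. \tag{2.6}
$$
Itô's formula for $\|u\|^2$, $Z$ and $Z^2$ gives
$$
\mathbb E(Z+a\|u\|^2)=\lambda\varepsilon,\qquad \mathbb EP=\lambda\eta,\qquad \mathbb E\,ZP\le3\varepsilon\eta\lambda^2. \tag{2.7}
$$
By Cauchy–Schwarz and $\|\tilde\omega\|\le\|\nabla\omega\|$,
$$
\mathbb E\,ZP^{1/2}+\mathbb E\,Z^{1/2}P\lesssim\lambda^{3/2},\qquad \mathbb E\|\tilde\omega\|^4\lesssim\lambda^2. \tag{2.8}
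$$

We use three auxiliary parameters:
$$
N=\lambda^{1/300},\qquad M=N^{1/7},\qquad Y=\lambda/R .
$$
Under (1.2), $R^4\le M$ and $\log L\lesssim M^{1/4}$.

## 3. The zonal flow

The function $U$ is even, has mean zero, and satisfies $\bar\omega=-U'$. Write
$$
U=\frac1L\sum_mU_m\cos my,\qquad U_m=\int U\cos my,
$$
where $m$ runs over the positive multiples of $\pi/L$.

Let $\rho=R/\lambda$. The potential vorticity $Q=y+\rho\omega$ satisfies
$$
dQ+R\,u\cdot\nabla Q\,dt=(\Delta Q-a\rho\omega)\,dt+\rho\sqrt\lambda\sum_jg_j\,dB_j .
$$
Define
$$
V_m=-\frac1{\rho m^2}\int\cos mQ\quad(m>0),\qquad V_0=\frac\rho2Z .
$$
These quantities are conserved by the unforced inviscid equation. Note that $\mathbb EV_0\lesssim R$. The next lemma is a stochastic Fourier version of the finite-amplitude wave activity identity of Nakamura and Zhu [19].

**Lemma 3.1.** *Assume only that $D\ge1$. For $m>0$ we have $|V_m-U_m|\le V_0$. For $m\ge0$, with $\gamma_m=m^2+a$,*
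$$
dV_m=(-\gamma_mV_m+s_m^+-s_m^-)\,dt+d\mathcal M_m. \tag{3.1}
$$
*The martingale $\mathcal M_m$ has mean quadratic variation $O(R^2)$ per unit time, and*
$$
|s_m^+|\le s_0^+=R\eta,\qquad |s_m^-|\le s_0^-\le\rho P,\qquad \mathbb E(s_0^+-s_m^+)\lesssim Rm .
$$

*Proof.* For $m=0$ this is (2.6), with $s_0^-=\rho\|\nabla\omega\|^2+aV_0$.

For $m>0$, put $\Phi(q)=-\cos(mq)/(\rho m^2)$, so that $|\Phi''|\le1/\rho$. We have $\int\Phi(y)=0$ and $\int\Phi'(y)\rho\omega=U_m$. Taylor's formula, centered first at $y$ and then at $Q$, gives
$$
|V_m-U_m|\le V_0,\qquad \int\Phi'(Q)\rho\omega=V_m+\theta_mV_0\quad\text{with }|\theta_m|\le1 .
$$
Also, $|\nabla Q|^2=\rho^2|\nabla\omega|^2+2\partial_yQ-1$ and $\int\Phi''(Q)\partial_yQ=0$. Hence
$$
\int\Phi'(Q)\Delta Q=-\int\Phi''(Q)|\nabla Q|^2=-m^2V_m-\rho\int\cos(mQ)|\nabla\omega|^2 .
$$
Itô's formula now gives (3.1), with
$$
s_m^+=\frac R2\int\cos(mQ)\sum_jg_j^2,\qquad s_m^-=\rho\int\cos(mQ)|\nabla\omega|^2+a\theta_mV_0,
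$$
and $d\mathcal M_m=\rho\sqrt\lambda\sum_j\langle\Phi'(Q),g_j\rangle\,dB_j$.

Since $\bar g_j=0$, we may replace $\Phi'(Q)$ in $d\mathcal M_m$ by $\Phi'(Q)-\Phi'(y)$. This difference is bounded by $|\omega|$. So the rate of quadratic variation is at most $2\eta\rho^2\lambda Z$, which has mean $O(R^2)$.

Finally, $1-\cos mQ\le m|Q|$, and the $g_j$ have fixed compact support. So $s_0^+-s_m^+\lesssim Rm(1+\rho Z^{1/2})$, and $\rho\,\mathbb EZ^{1/2}\lesssim D^{-1/2}\le1$. ∎

The second estimate of Theorem 2 follows directly.

**Lemma 3.2.** *If $D\ge1$ and $0<\mu\le1$, then $\mathbb E\|\bar\omega_{\ge\mu}\|^2\lesssim\lambda\big((D\mu)^{-1/2}+D^{-2/5}\big)$.*

*Proof.* Let $K=D^{1/5}$, and let $\sum'$ denote $\frac1L\sum_{\mu\le m\le K}$. By Cauchy–Schwarz,
$$
\sum{}'|V_m|\lesssim(Z/\mu)^{1/2}+KV_0,\qquad \sum{}'m^2|U_m|\lesssim(KP)^{1/2}.
$$
Apply Itô's formula to $V_m^2$ and use (2.7) and (2.8):
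$$
\mathbb E\sum{}'m^2V_m^2\lesssim\mathbb E\Big[(R+\rho P)\sum{}'|V_m|\Big]+KR^2\lesssim R(\lambda/\mu)^{1/2}+KR^2 .
$$
Next, $U_m^2\le V_m^2+2|U_m|V_0$, and $\mathbb E\,V_0(KP)^{1/2}\lesssim R(K\lambda)^{1/2}$. The modes $m>K$ contribute at most $\lambda\eta K^{-2}$. Thus
$$
\lambda^{-1}\mathbb E\|\bar\omega_{\ge\mu}\|^2\lesssim(D\mu)^{-1/2}+K/D+(K/D)^{1/2}+K^{-2},
$$
which is the claim. ∎

We assume (1.2) for the rest of the paper. Split $U=U^\flat+U^\sharp$, where $U^\flat$ contains the modes $m\le1/N$. Split $\bar\omega$ in the same way. By Lemma 3.2,
$$
\|U^\sharp\|\le N\|\bar\omega^\sharp\|,\qquad \mathbb E\|\bar\omega^\sharp\|^2\lesssim\lambda N^{-4}. \tag{3.2}
$$

Call a smooth, real, even, $2L$-periodic function $W(y)$ *admissible* if
$$
W\le W(0)+M,\qquad \|W'\|_\infty\le M,\qquad \|W^{(n)}\|_\infty\le1/R\quad(n=2,3,4).
$$
The first condition is the one that prevents trapping.

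**Lemma 3.3.** *At any fixed time, $RU^\flat$ is admissible with probability $1-O(1/R)$. Moreover, $X_t:=\|U^\flat(t,\cdot)-U^\flat(0,\cdot)\|_\infty$ satisfies $\mathbb EX_t\lesssim R^2/N$ for $0\le t\le R$.*

*Proof.* Let $0<m\le1$. Duhamel's formula for (3.1) and stationarity give $\mathbb E|V_m|\lesssim R/\gamma_m$. Using (3.1) again, together with $|U_m-V_m|\le V_0$, we get
$$
\mathbb E|U_m|\lesssim R/m^2,\qquad \mathbb E|U_m(t)-U_m(0)|\lesssim R(1+t). \tag{3.3}
$$

The negative part of $U_m$ is much smaller. We have $U_m\ge V_m-V_0$, and
$$
d(V_m-V_0)=\big[-\gamma_m(V_m-V_0)-m^2V_0-(s_0^+-s_m^+)+(s_0^--s_m^-)\big]dt+d(\mathcal M_m-\mathcal M_0).
$$
The term $s_0^--s_m^-$ is nonnegative, wherever the dissipation takes place. Drop it and apply Duhamel's formula:
$$
\mathbb E(U_m)_-\lesssim\frac{m^2R+mR}{\gamma_m}+\frac R{\sqrt{\gamma_m}}\lesssim\frac Rm .
$$
Therefore
$$
\mathbb E\sup_y\big(U^\flat(t,y)-U^\flat(t,0)\big)\le\frac2L\sum_{m\le1}\mathbb E(U_m)_-\lesssim R\log L .
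$$

Summing (3.3) over $m\le1/N$ gives the bound on $X_t$. It also gives $\mathbb E\|\partial_yU^\flat\|_\infty\lesssim R\log L$, and $\mathbb E\|\partial_y^nU^\flat\|_\infty\lesssim R/N$ for $n\ge2$. By Markov's inequality, admissibility fails with probability $\lesssim R^2M^{-1}\log L+R^3/N\lesssim1/R$. ∎

**Lemma 3.4.** $\ \mathbb E\int_{|y|\ge Y}\tilde\omega^2\lesssim\lambda R^{-1/2}$.

*Proof.* Let $\theta(y)=1-\chi(2y/Y)$ for $|y|\le L$. It vanishes on the supports of the $g_j$. Stationarity of $\int\theta\omega^2$ gives
$$
\mathbb E\int\theta|\nabla\omega|^2\le-\lambda\,\mathbb E\int\theta u_2\omega+\frac R2\,\mathbb E\int\theta'u_2\omega^2+\frac12\,\mathbb E\int\theta''\omega^2 .
$$
Since $u_2$ has no zonal part, $\|u_2\|_\infty\lesssim\|u_2\|_{H^2}\lesssim P^{1/2}$. By (2.7) and (2.8), the last two terms are $O(R^2\lambda^{1/2})$.

For the first term, use the zonal momentum equation
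$$
\partial_tU=R\,\overline{u_2\omega}+U''-aU .
$$
By stationarity, $\int U=0$ and (2.7),
$$
R\,\Big|\mathbb E\int\theta u_2\omega\Big|=\Big|\mathbb E\int\big(\theta'U'+a(\theta-1)U\big)\Big|\lesssim(\lambda/Y)^{1/2}+(a\lambda Y)^{1/2}\lesssim R^{1/2}.
$$
Hence $\mathbb E\int\theta|\nabla\omega|^2\lesssim\lambda R^{-1/2}$. Poincaré's inequality in $x$ finishes the proof. ∎

## 4. Linear waves on an admissible flow

Fix a deterministic admissible $W$. Let $z$ be the centered Gaussian process defined by
$$
dz=\big[-W\partial_xz+\lambda\mathcal Lz+(\Delta-a)z\big]dt+\sqrt\lambda\sum_jg_j\,dB_j,\qquad z(0)=0. \tag{4.1}
$$
Put $p=-i\partial_y$. On the mode $e^{ikx}$, the generator is
$$
\mathcal G_k=-ikW+i\lambda k(k^2+p^2)^{-1}-(p^2+k^2+a).
$$
In the next two lemmas, $g(y)$ is the coefficient of $e^{ikx}$ in one of the $g_j$. All functions live on $\mathbb R/2L\mathbb Z$. By complex conjugation we may take $1\le k\le k_0$.

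We need two elementary commutator bounds. If $f(l)=\int_{\mathbb R}\check f(t)e^{itl}dt$, put $\|f\|_A=\int_{\mathbb R}|\check f|$. This norm is invariant under dilations, and $\|f\|_A\lesssim\|f\|_{H^1(\mathbb R)}$. For a self-adjoint operator $\mathsf X$ and a function $b$ with $b'=f$,
$$
b(\mathsf X)=b(0)+\int_{\mathbb R}\check f(t)\,\frac{e^{it\mathsf X}-1}{it}\,dt. \tag{4.2}
$$
Duhamel's formula gives the first bound below. Taylor's formula gives the second, since $e^{itp}$ is a translation:
$$
\|[b(\mathsf X),\mathsf Y]\|\le\|b'\|_A\|[\mathsf X,\mathsf Y]\|,\qquad \big\|[b(p),\phi(y)]+i\phi'b'(p)\big\|\le\|b''\|_A\|\phi''\|_\infty. \tag{4.3}
$$

**Lemma 4.1 (no trapping).** $\ \displaystyle\int_0^\infty\|e^{t\mathcal G_k}g\|_{L^2(|y|\le Y)}^2\,dt\lesssim R^{-2/5}$.

*Proof.* Put
$$
h(l)=\frac1{k^2}-\frac1{k^2+l^2},\qquad H=\frac{W-W(0)}\lambda+h(p).
$$
Up to a time-dependent phase, $f=e^{t\mathcal G_k}g$ solves
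$$
\partial_tf=-ik\lambda Hf-(p^2+k^2+a)f. \tag{4.4}
$$
It is odd, and $\sup_t\|f\|^2+\int_0^\infty\|f\|_{H^1}^2dt\lesssim1$.

Let $G(s)=(1-\chi(Rs))1_{s>0}$. Split $f=f^0+f^1$, where $f^1=G(H)f$. By (4.3), $\|[G(H),p]\|\lesssim RM/\lambda$. Hence $\|f^i\|_{H^1}\lesssim\|f\|_{H^1}$. Each $f^i$ solves (4.4) with an error $\pm[p^2,G(H)]f$, whose $H^{-1}$ norm is $O(\lambda^{-1/2}\|f\|_{H^1})$.

*Step 1: $f^0$ is small.* The energy inequality gives
$$
\int_0^\infty\|f^0\|^2dt\lesssim\|(1-G(H))g\|^2+\lambda^{-1/2}.
$$
We have $|W-W(0)|\le M|y|$ for $|y|\le L$. Also $\big\||y|e^{ish(p)}g\big\|\lesssim1+|s|$, because $[h(p),|y|]$ is bounded by (4.3). Duhamel's formula and (4.2) then give
$$
\|(G(H)-G(h(p)))g\|\lesssim\frac M\lambda\big(\|G'\|_A+\|G''\|_A\big)\lesssim\frac{MR^2}\lambda .
$$
The function $1-G(h(l))$ is supported in $|l|\lesssim R^{-1/2}$, and the Fourier transform of $g$ is bounded. Thus $\int_0^\infty\|f^0\|^2dt\lesssim R^{-1/2}$.

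*Step 2: $f^1$ has almost no low wavenumbers.* Define $l_0\asymp R^{-1/2}$ by $h(2l_0)=1/(2R)$. Put
$$
\chi_0=\chi(p/l_0),\qquad H_0=\frac{W-W(0)}\lambda+\min\Big(h(p),\frac1{2R}\Big).
$$
Because $W\le W(0)+M$, we have $H_0\le3/(4R)$. Let $\mathsf E=1_{[1/R,\infty)}(H)$, so that $f^1=\mathsf Ef^1$. Differentiating $e^{sH_0}\chi_0e^{-sH}\mathsf E$ in $s$ gives
$$
\chi_0\mathsf E=\int_0^\infty e^{sH_0}(\chi_0H-H_0\chi_0)e^{-sH}\mathsf E\,ds .
$$
Here $\chi_0H-H_0\chi_0=\lambda^{-1}[\chi_0,W]$ has norm $O(M/(\lambda l_0))$. Therefore
$$
\|\chi_0f^1\|\lesssim\frac{RM}{\lambda l_0}\|f\|\lesssim\lambda^{-1/2}\|f\|. \tag{4.5}
$$

*Step 3: a Morawetz estimate.* Let $b(l)=(1-\chi(2l/l_0))1_{l>0}$ and $w=b(p)f^1$. By oddness and (4.5), $f^1(y)=w(y)-w(-y)$ up to an error $O(\lambda^{-1/2}\|f\|)$ in $L^2$. So it suffices to estimate $w$.

The function $b'$ is supported where $\chi(l/l_0)=1$. By (4.3) and (4.5),
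$$
\|[b(p),W]f^1\|\lesssim Ml_0^{-1}\|\chi_0f^1\|+l_0^{-2}\|W''\|_\infty\|f\|\lesssim\|f\| .
$$
Thus $\partial_tw=-ik\lambda Hw+F$, with $\|F\|_{H^{-1}}+\|w\|_{H^1}\lesssim\|f\|_{H^1}$.

Let $\vartheta=\chi(y/Y)$. Choose a periodic function $\phi=O(1)$ with $\phi'=\vartheta^2/Y-c_0/L$, where $c_0=\frac12\int_{\mathbb R}\chi^2$. Using (4.3) and $\lambda\le L$, we get
$$
\frac d{dt}\langle\phi w,w\rangle=k\lambda\langle i[h(p),\phi]w,w\rangle+O(\|f\|_{H^1}^2)=kR\operatorname{Re}\langle\vartheta^2h'(p)w,w\rangle+O(\|f\|_{H^1}^2).
$$

On the support of $b$, the function $h'$ agrees with
$$
q(l)=\frac{2l_0\,n(l/l_0)}{(k^2+l^2)^2},
$$
where $n$ is a fixed smooth positive function with $n(s)=|s|$ for $|s|\ge\frac12$. By (4.3), $\|[q(p),\vartheta]\|\lesssim1/(l_0Y)\le1/R$. Integrating in time, we obtain
$$
\int_0^\infty\langle q(p)\vartheta w,\vartheta w\rangle\,dt\lesssim1/R .
$$
Finally, $q(l)\gtrsim R^{-3/5}$ for $|l|\le R^{1/5}$. So $1\lesssim R^{3/5}q(l)+R^{-2/5}l^2$ for every $l$. This gives $\int_0^\infty\|\vartheta w\|^2dt\lesssim R^{-2/5}$. ∎

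The next lemma is a local smoothing estimate. It shows that the covariance operator of $z$ has norm $O(M^7)$, although its trace may be of order $\lambda$.

**Lemma 4.2.** *For every $\phi\in H^{-3}$,*
$$
\lambda\int_0^\infty|\langle e^{t\mathcal G_k}g,\phi\rangle|^2dt\lesssim M^7\|\phi\|_{H^{-3}}^2 .
$$

*Proof.* We may take $\phi$ odd. If $\partial_tf=\mathcal G_kf$, then $\frac d{dt}\|f\|\le-\|f\|$, and for $1\le n\le3$,
$$
\frac d{dt}\|\partial_y^nf\|\le-\|\partial_y^nf\|+CM\|f\|_{H^{n-1}} .
$$
By induction and duality, $\phi_t=e^{t\mathcal G_k^*}\phi$ satisfies $\|\phi_t\|_{H^{-3}}\lesssim M^3e^{-t/2}\|\phi\|_{H^{-3}}$.

Since $g$ is odd, $\kappa(y)=\int_{-\infty}^yg^*$ is even and compactly supported. Put $\psi=\kappa*\phi_t$ and $w=(k^2+p^2)\psi$. Then $\psi(0)=0$ and $|\psi'(0)|=|\langle g,\phi_t\rangle|$. Moreover,
$$
\partial_tw=ikWw-i\lambda k\psi+F,\qquad \|w\|_{H^1}\lesssim\|\phi_t\|_{H^{-3}},\qquad \|F\|_{H^1}\lesssim M\|\phi_t\|_{H^{-3}} .
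$$
Indeed, $F$ consists of the dissipative term and a commutator. The commutator has kernel $ik(k^2\kappa-\kappa'')(y-y')\,(W(y')-W(y))$. This kernel is supported in $|y-y'|\lesssim1$, and it is $O(M)$ together with its derivatives up to order four.

A direct computation gives
$$
\partial_t\operatorname{Im}(w^*w')=\lambda k\,\partial_y\big(|\psi'|^2-\operatorname{Re}\psi^*\psi''\big)+kW'|w|^2+\operatorname{Im}(F^*w'+w^*F').
$$
Multiply by $1-y/L$ and integrate over $[0,L]$. Since $\lambda\le L$,
$$
\frac d{dt}\int_0^L\Big(1-\frac yL\Big)\operatorname{Im}(w^*w')\,dy=-\lambda k|\psi'(0)|^2+O\big(M\|\phi_t\|_{H^{-3}}^2\big).
$$
Integrating in time proves the lemma. ∎

**Corollary 4.3.** *Uniformly in $t\ge0$ and in admissible $W$,*
$$
\mathbb E\|z\|^4\lesssim\lambda^2,\qquad \mathbb E\int_{|y|\le Y}z^2\lesssim\lambda R^{-2/5},\qquad \mathbb E|\langle z,\phi\rangle|^2\lesssim M^7\|\phi\|^2,\qquad \mathbb E\|z\|_{C^1}^2\lesssim M^8 .
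$$

*Proof.* Itô's formula gives $\mathbb E\|z\|^2\le\lambda\eta$, and $z$ is Gaussian. This proves the first bound. The next two follow from the Itô isometry and Lemmas 4.1 and 4.2.

For the last bound, apply Lemma 4.2 to a Dirac mass and its first two derivatives. This shows that $z$, $\nabla z$ and $\nabla^2z$ have pointwise variance $O(M^7)$. For $q\ge4$, Sobolev's inequality on unit squares and the Gaussian moment bounds give
$$
(\mathbb E\|z\|_{C^1}^q)^{1/q}\lesssim\sqrt q\,L^{1/q}M^{7/2}.
$$
Take $q=\log L$. ∎

## 5. The eddies are linear waves

We return to a stationary solution of (2.5). Let $W=RU^\flat(0,\cdot)$ if this profile is admissible, and $W=0$ otherwise. Let $z$ solve (4.1) with this $W$ and with the same Brownian motions as $\omega$. Conditionally on $\omega(0)$, the process $z$ is Gaussian and Corollary 4.3 applies.

**Proposition 5.1.** $\ \displaystyle\frac1R\int_0^R\mathbb E\|\tilde\omega-z\|^2dt\lesssim\lambda R^{-1/2}$.

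Let $\Gamma$ be the event that $RU^\flat(0,\cdot)$ is admissible and
$$
\sup_{0\le t\le R}\big(\|\omega\|^2+\|z\|^2\big)\le\lambda M .
$$
By (2.6), its analogue for $z$, and Doob's inequality, this supremum has mean $O(\lambda R)$. Together with Lemma 3.3, this gives $\mathbb P(\Gamma^c)\lesssim1/R$.

The fourth moments of $\|\tilde\omega\|$ and $\|z\|$ are $O(\lambda^2)$. So $\Gamma^c$ contributes $O(\lambda R^{-1/2})$ to the left side of the proposition. Since $\|\tilde\omega-z\|\le\|\nabla(\omega-z)\|$, it suffices to prove
$$
\mathbb E\,1_\Gamma\int_0^R\|\nabla(\omega-z)\|^2dt\lesssim\lambda. \tag{5.1}
$$

### 5.1 Reduction to three-wave interactions

Subtract (4.1) from (2.5). The noise cancels. Since the velocity fields are divergence-free and $\mathcal L$ is skew-adjoint,
$$
\frac12\frac d{dt}\|\omega-z\|^2+\|\nabla(\omega-z)\|^2\le-\big\langle(Ru-(W,0))\cdot\nabla z,\ \omega\big\rangle. \tag{5.2}
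$$

Let $\Pi_N$ be the Fourier multiplier with symbol $\chi(|\xi|/N)1_{k\ne0}$. Define the trilinear form
$$
\mathcal B(f_0,f_1,f_2)=\int\big(\nabla^\perp\Delta^{-1}\Pi_Nf_1\cdot\nabla\Pi_{4N}f_0\big)\,\Pi_Nf_2 .
$$
If $f_0$ has no zonal part, the multiplier $\Pi_{4N}$ can be omitted.

On $\Gamma$, the inner product in (5.2) equals $R$ times the sum of $\mathcal B(z,\omega,\omega)$ and four error terms. These terms satisfy
$$
\begin{aligned}
\big|\langle(U^\flat(t,\cdot)-U^\flat(0,\cdot))\partial_xz,\omega\rangle\big|&\lesssim X_t\,\lambda M,\\
\big|\langle U^\sharp\partial_xz,\omega\rangle+\langle\tilde u\cdot\nabla z,\bar\omega^\sharp\rangle\big|&\lesssim N\|\bar\omega^\sharp\|\,\|z\|_{C^1}(\lambda M)^{1/2},\\
\big|\langle\tilde u\cdot\nabla z,\bar\omega^\flat\rangle\big|=\big|\langle u_2z,\partial_y\bar\omega^\flat\rangle\big|&\lesssim N^{-1}\|z\|_{C^1}\,\lambda M,\\
\big|\langle\tilde u\cdot\nabla z,\tilde\omega\rangle-\mathcal B(z,\omega,\omega)\big|&\lesssim N^{-1}\|\nabla\omega\|\,\|z\|_{C^1}(\lambda M)^{1/2}.
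\end{aligned}
$$
By Lemma 3.3, (3.2), (2.7) and Corollary 4.3, each right side has mean $O(\lambda M^5/N)$. This is $O(\lambda/R^2)$. Hence (5.1) will follow from
$$
R\;\mathbb E\,1_\Gamma\Big|\int_0^R\mathcal B(z,\omega,\omega)\,dt\Big|\lesssim\lambda. \tag{5.3}
$$

We separate the resonant part of $\mathcal B$ by averaging along the free wave flow. Let $T=\lambda^{1/5}$ and
$$
\Theta(f_0,f_1,f_2)=\frac1T\int_0^\infty e^{-s/T}\,\mathcal B(e^{s\mathcal L}f_0,e^{s\mathcal L}f_1,e^{s\mathcal L}f_2)\,ds .
$$
Let $\|f\|_N$ be the $L^2$ norm of the part of $f$ with $k\ne0$ and $|\xi|\le8N$. Bernstein's inequality gives
$$
\|f\|_N\lesssim N\|f\|_{L^1},\qquad |\Theta(f_0,f_1,f_2)|\lesssim N^2\|f_0\|_N\|f_1\|_N\|f_2\|_N. \tag{5.4}
$$

### 5.2 The resonant part

We have no information about the phases of $\omega$, or about its correlation with $z$. We therefore bound $\Theta(z,\cdot,\cdot)$ in operator norm.

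Let $\mathsf A$ be the matrix with entries $\Theta(z,e_\xi,e_\zeta)$, indexed by the eddy modes with $|\xi|,|\zeta|\le2N$. Then
$$
|\Theta(z,f_1,f_2)|\le\|\mathsf A\|\,\|f_1\|_N\|f_2\|_N. \tag{5.5}
$$

**Lemma 5.2.** *At each time, $\mathbb E\|\mathsf A\|\lesssim M^4N^5\lambda^{-1/50}$.*

*Proof.* Condition on $\omega(0)$. Then $\mathsf A$ is a centered Gaussian matrix of size $d\lesssim N^2L$. We use the following bound, valid for every finite sum of fixed complex $d\times d$ matrices with independent standard Gaussian coefficients [21, Theorem 4.1.1]:
$$
\mathbb E\|\mathsf A\|\le\sqrt{2v\log(2d)},\qquad v=\max\big(\|\mathbb E\,\mathsf A\mathsf A^*\|,\ \|\mathbb E\,\mathsf A^*\mathsf A\|\big).
$$

Write $\mathcal Le_\xi=i\varpi(\xi)e_\xi$, where $\varpi(\xi)=k/|\xi|^2$. Put $\Omega=\varpi(\xi)+\varpi(\zeta)-\varpi(\xi+\zeta)$. The entry $\mathsf A_{\xi\zeta}$ vanishes if $\xi+\zeta$ is zonal, and we omit such pairs. For all other pairs,
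$$
\mathsf A_{\xi\zeta}=\frac{c(\xi,\zeta)}{\sqrt{2L}\,(1-iT\Omega)}\int z\,e_{\xi+\zeta},\qquad |c(\xi,\zeta)|\le2N .
$$
The covariance bound in Corollary 4.3 gives, for any vector $(f_\xi)$,
$$
\mathbb E\sum_\zeta\Big|\sum_\xi\mathsf A_{\xi\zeta}f_\xi\Big|^2\lesssim M^7N^2\sum_\xi|f_\xi|^2\,\frac1L\sum_\zeta\frac1{1+T^2\Omega^2}.
$$

Fix $\xi$ and the first coordinate of $\zeta$. Then $\Omega\,|\zeta|^2|\xi+\zeta|^2$ is a quartic polynomial in the second coordinate of $\zeta$. Its leading coefficient is $\varpi(\xi)$, and $|\varpi(\xi)|\ge(2N)^{-2}$. Hence $T|\Omega|\gtrsim N^{-6}T^{1/5}$, except within distance $T^{-1/5}$ of its four roots. It follows that
$$
\frac1L\sum_\zeta\frac1{1+T^2\Omega^2}\lesssim N(T^{-1/5}+L^{-1})+N^2\cdot N^6T^{-1/5}\lesssim N^8T^{-1/5}.
$$
The same argument applies with $\xi$ and $\zeta$ exchanged. So $v\lesssim M^7N^{10}\lambda^{-1/25}$. Since $\log(2d)\lesssim M$, the lemma follows. ∎

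By (5.5) and Lemma 5.2,
$$
R\;\mathbb E\,1_\Gamma\int_0^R|\Theta(z,\omega,\omega)|\,dt\lesssim R^2M^5N^5\lambda^{49/50}\le N^6\lambda^{49/50}=\lambda. \tag{5.6}
$$

### 5.3 The nonresonant part

We remove $\mathcal B-\Theta$ by a normal form argument. For a linear operator $\mathsf X$, write
$$
\Theta_{\mathsf X}=\Theta(\mathsf Xz,\omega,\omega)+\Theta(z,\mathsf X\omega,\omega)+\Theta(z,\omega,\mathsf X\omega).
$$
Integration by parts in $s$ gives $\Theta_{\mathcal L}=T^{-1}(\Theta-\mathcal B)(z,\omega,\omega)$.

The drift of $\omega$ is $(\lambda\mathcal L-W\partial_x)\omega+F$, where
$$
F=(\Delta-a)\omega-\operatorname{div}\big((Ru-(W,0))\omega\big).
$$
Itô's formula for the cubic polynomial $\Theta(z,\omega,\omega)$ therefore reads
$$
\frac\lambda T(\mathcal B-\Theta)(z,\omega,\omega)\,dt=-d\,\Theta(z,\omega,\omega)+(I_1+I_2+I_3)\,dt+d\mathcal M. \tag{5.7}
$$
Here $\mathcal M$ is a martingale, and
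$$
\begin{aligned}
I_1&=-\Theta_{W\partial_x},\\
I_2&=\Theta(z,F,\omega)+\Theta(z,\omega,F),\\
I_3&=\Theta((\Delta-a)z,\omega,\omega)+\lambda\sum_j\big[\Theta(g_j,g_j,\omega)+\Theta(g_j,\omega,g_j)+\Theta(z,g_j,g_j)\big].
\end{aligned}
$$
We estimate these terms on $\Gamma$.

*The term $I_1$.* The profile $W$ may be very large, but only $W'$ enters. The integrand defining $\Theta$ is a sum of two expressions of the form
$$
\int\prod_{n=0}^2\Lambda_ne^{s\mathcal L}f_n .
$$
Each $\Lambda_n$ is a multiplier supported in $k\ne0$, $|\xi|\le8N$. Its symbol is $O(N)$, and $\|\partial_l\Lambda_n(k,\cdot)\|_{H^1(\mathbb R)}\lesssim N$.

By Leibniz's rule, $\int W\partial_x(\phi_0\phi_1\phi_2)=0$ for any three functions. So $I_1$ is an average of terms in which one factor is replaced by $[\Lambda_ne^{s\mathcal L},W]\partial_xf_n$.

By (4.3), $\|[\Lambda_n,W]\|\lesssim NM$ and $\|[e^{s\mathcal L},W]\|\le s\|[\mathcal L,W]\|\lesssim sM$. Since $W$ preserves $k$, the replaced factor has $L^2$ norm $O(N^2M(1+s)\|f_n\|)$. Bound one of the other two factors in $L^\infty$ by Bernstein's inequality. This gives
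$$
|I_1|\lesssim N^4MT(\lambda M)^{3/2}\le N^5T\lambda^{3/2}.
$$

*The term $I_2$.* On $\Gamma$ we have $F=F_1+F_2$, where
$$
F_1=(\Delta-a)\omega-R\operatorname{div}\big((\tilde u+(U^\sharp,0))\omega\big),\qquad F_2=-R\big(U^\flat(t,\cdot)-U^\flat(0,\cdot)\big)\partial_x\omega .
$$
By (5.4) and (3.2), $\|F_1\|_N\lesssim RN^3\lambda M$. Also $\|F_2\|_N\lesssim RNX_t(\lambda M)^{1/2}$. Use (5.5) for $F_1$ and (5.4) for $F_2$:
$$
|I_2|\lesssim N^4\lambda^{3/2}\big(\|\mathsf A\|+X_t\big).
$$
The last factor has mean $O(1)$, by Lemmas 5.2 and 3.3.

*The remaining terms.* By (5.4), $|I_3|+|\Theta(z,\omega,\omega)|\lesssim N^5\lambda^{3/2}$ on $\Gamma$. On the whole probability space, the quadratic variation of $\mathcal M$ has rate $O\big(\lambda N^4(\|\tilde\omega\|^4+\|z\|^4)\big)$. Hence $\mathbb E|\mathcal M(R)|\lesssim R^{1/2}N^2\lambda^{3/2}$.

Now integrate (5.7) over $[0,R]$ and multiply by $RT/\lambda$:
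$$
R\;\mathbb E\,1_\Gamma\Big|\int_0^R(\mathcal B-\Theta)(z,\omega,\omega)\,dt\Big|\lesssim R^2N^5T^2\lambda^{1/2}=R^2N^5\lambda^{9/10}\le\lambda .
$$
Together with (5.6), this proves (5.3), and hence Proposition 5.1. ∎

## 6. Proof of Theorem 2

The zonal estimate is Lemma 3.2. For the eddies, stationarity gives
$$
\mathbb E\|\tilde\omega\|^2\le\mathbb E\int_{|y|\ge Y}\tilde\omega^2+\frac2R\int_0^R\Big(\mathbb E\int_{|y|\le Y}z^2+\mathbb E\|\tilde\omega-z\|^2\Big)dt .
$$
By Lemma 3.4, Corollary 4.3 and Proposition 5.1, the right side is $O(\lambda R^{-2/5})$. Undoing the rescaling proves Theorem 2. By Section 2.1, Theorem 1 follows. ∎
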